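\documentclass{article}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\clog}{c^{\log}}
\newcommand{\ctop}{c_{\mathrm{top}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{On the Arithmetic Genus of Tropical Manifolds \\ via Bergman Fans}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A tropical manifold is a space which is locally a tropical linear space. L\'opez de Medrano, Rinc\'on and Shaw defined its Chern classes, and conjectured that the Todd genus of a compact tropical manifold is its topological Euler characteristic. We prove this conjecture in every dimension, without assuming that the manifold is projective, rational, or the tropicalization of a variety. More generally, we prove the Hirzebruch--Riemann--Roch formula for all sheaves of tropical differential forms, and show that the Chern numbers are always those of a smooth projective variety.
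\end{abstract}

\section*{Introduction}

Let $X$ be a compact tropical manifold. Informally, this is a polyhedral space which near each point looks like the Bergman fan of a matroid, and which may have a boundary at infinity. In dimension one it is a metric graph. Its first Chern class gives a vertex of valency $k$ the weight $2-k$, and half of the total weight is the number of vertices minus the number of edges. For a complex projective manifold of any dimension, the corresponding statement is Hirzebruch's theorem that the arithmetic genus $\chi(\cO)$ is the degree of the Todd class \cite{hirzebruch}.

L\'opez de Medrano, Rinc\'on and Shaw constructed Chern classes for all tropical manifolds, and conjectured in \cite[Section~6]{LRS23} that
$$\deg\td(X)=\chi(X),$$
where $\chi$ is the topological Euler characteristic. For surfaces this is Noether's formula. It was proved by Shaw for surfaces built from toric ones by modifications and sums \cite{shaw15}, and in \cite{LRS23} for surfaces with a Delzant face structure. Cartwright proved a version for two-dimensional tropical complexes \cite{cartwright}. If $X$ is the tropical limit of a family of projective manifolds, then its Hodge numbers and Chern classes can be compared with classical ones \cite{IKMZ,LRS23}. In general there is no such family, not even locally, since a matroid need not be realisable. To our knowledge the conjecture was open in every dimension above two, and for general surfaces.

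We prove the conjecture. In fact we compute the Euler characteristic of each sheaf of tropical $p$-forms from the Chern classes; the conjecture is the case $p=0$. The same method shows that tropical Chern numbers satisfy all the congruences which hold for complex manifolds.

The one-dimensional case resembles the way in which Schicho, Tewari and Warren compute the genus of a planar linkage \cite{STW}. They show that its tropical configuration curve is locally a tropical line, and conclude from \cite{jell} that the genus can be found by counting vertices and edges. The principle at work is that each cell stands for a linear space, and a linear space contributes exactly one to the arithmetic genus. A similar count appears in our proof, where there is no algebraic variety to compare with. Locally, the missing linear space is replaced by a signed sum of realisable ones, a method due to Berget, Eur, Spink and Tseng \cite{BEST}; related Riemann--Roch formulas for a single matroid are found in \cite{LLPP,cheng}. Globally, the missing degeneration is replaced by an identity for barycentric coordinates. It imitates inclusion--exclusion on a normal crossing fiber. The use of a unimodular triangulation in place of such a fiber is familiar from \cite{cartwright,AP}.

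As an application, we return to the intersections of a Bergman fan with a mirrored Bergman fan which appear in \cite{STW}. We obtain a formula for their Euler characteristic, for any two matroids and in any dimension.

\section{The Statement of the Problem, \\ and a Theorem on Bergman Fans}

\subsection{The Statement of the Problem}\label{sec:statement}

Let $M$ be a loopless matroid of rank $r$ on a set $E$. Its \emph{Bergman fan} $B(M)\subseteq\R^E/\R\mathbf 1$ consists of the vectors whose minimum on each circuit is attained at least twice. It has dimension $r-1$, and near each of its points it is a translate of another Bergman fan \cite{AK}. Writing $T_M$ for the Tutte polynomial, we put
$$P_M(y):=\frac{y^r\,T_M(1+1/y,0)}{1+y}.$$
If $M$ is realised over $\mathbb C$, this is the Poincar\'e polynomial of the complement of the projective hyperplane arrangement. We always have $P_M(0)=1$. For a matroid with a loop, the same formula gives $P_M=0$. Let $\T:=\R\cup\{\infty\}$.

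\begin{definition}
A \emph{tropical manifold} of dimension $d$ is a Hausdorff space $X$ with an atlas of charts onto open subsets of $d$-dimensional spaces $B(M)\times\T^k$. The transition maps are required to be locally integral affine (an integer matrix followed by a real translation), extended continuously to infinity. The points with only finite coordinates form the subset $X^\circ$, and the other points form the \emph{boundary}.
\end{definition}

From now on $X$ is compact. Each point $p$ is the point $(0,\infty,\dots,\infty)$ of some chart $B(M)\times\T^k$, and we set $P_p:=P_M$. By \cite{zharkov}, the coefficient of $y^i$ in $P_p$ is the dimension of the stalk at $p$ of the constructible sheaf $\mathcal F^i$ of tropical $i$-forms \cite{IKMZ}. We collect the Euler characteristics of these sheaves in the polynomial
$$\chi_y(X):=\sum_{i,q}(-1)^q\dim H^q(X,\mathcal F^i)\,y^i.$$
As $\mathcal F^0$ is the constant sheaf, $\chi_0(X)=\chi(X)$.

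A \emph{cycle} is a sum of balanced weighted polyhedral complexes, possibly of different dimensions; we allow weights in $\Q(y)$. The weight of a cycle $Z$ on a cell $\sigma$ is denoted by $Z(\sigma)$, and $\deg Z$ is the total weight of the zero-dimensional part. A piecewise affine function $\varphi$ with integer slopes acts on cycles by taking the corner locus \cite{AR}. These operators commute, and affine functions act as zero. If $\varphi$ is affine on the cells and vanishes on the cell $\tau$, then
\begin{equation}\label{eq:corner}
(\varphi\cdot Z)(\tau)=\sum_\sigma Z(\sigma)\,d\varphi(n_{\sigma/\tau}).
\end{equation}
Here $\sigma$ runs over the cells with facet $\tau$, and $n_{\sigma/\tau}$ is a primitive lattice normal pointing into $\sigma$. Products and power series of functions will always be meant as operators.

The cycles on $X^\circ$ form a commutative ring with unit $X^\circ$ \cite{shaw13,FR}. The product is local, is invariant under isomorphisms, and satisfies $(\varphi\cdot Z)\cdot Z'=\varphi\cdot(Z\cdot Z')$. By \cite{LRS23}, the Chern--Schwartz--MacPherson (CSM) cycles of the local matroids \cite{LRS20} glue to a cycle
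$$\clog=1+\clog_1+\dots+\clog_d$$
on $X^\circ$. Its weight on a $k$-dimensional cell with interior point $p$ is the value of $P_p(y)/(1+y)^k$ at $y=-1$. Each boundary stratum carries such a cycle too. The \emph{total Chern class} $c(X)$ is the sum of the closures of these cycles over all strata, including $X^\circ$.

Given a class $c=1+c_1+\dots+c_d$, we write formally $c=\prod_{i=1}^d(1+t_i)$, and define
$$\td(t):=\frac{t}{1-e^{-t}},\qquad \td(c):=\prod_{i=1}^d\td(t_i),\qquad H_y(c):=\prod_{i=1}^d(1+ye^{-t_i})\td(t_i).$$
If $c$ is the Chern class of a vector bundle $T$, then the coefficient of $y^i$ in $H_y(c)$ is $\ch(\wedge^iT^\vee)\td(T)$. More generally, for an integer polynomial $f$ in the exterior powers of $T$ and $T^\vee$, we write $R_f(c)$ for $\ch(f)\td(T)$, expressed in terms of $c$. We can now state our results.

\begin{theorem}\label{thm:main}
Every compact tropical manifold $X$ satisfies
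$$\deg H_y(c(X))=\chi_y(X).$$
In particular, $\deg\td(c(X))=\chi(X)$.
\end{theorem}

\begin{theorem}\label{thm:cobordism}
For every compact tropical manifold there is a smooth complex projective variety of the same dimension, not necessarily connected, with the same Chern numbers.
\end{theorem}

\subsection{A Theorem on Bergman Fans}

Let $X_E$ be the permutohedral toric variety, whose fan is the braid fan in $\R^E/\R\mathbf 1$. Following \cite{FS}, we identify Chow classes on a smooth complete toric variety with cycles supported on its fan. The divisor of a ray $\rho$ then corresponds to its \emph{Courant function} $x_\rho$. This is the conewise linear function with value one on the primitive generator of $\rho$, and zero on all other rays.

A matroid $M$ of rank $r$ on $E$ has tautological $K$-classes $\cS_M$ and $\cQ_M$ on $X_E$, of ranks $r$ and $|E|-r$. We need the following facts from \cite[Sections~5, 7, 8]{BEST}.
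\begin{enumerate}
\item[(F1)] If $M$ is loopless, then $\ctop(\cQ_M)=B(M)$, and $c(\cS_M)\ctop(\cQ_M)$ is the cycle $\clog$ of $B(M)$. If $M$ has a loop, then $\ctop(\cQ_M)=0$.
\item[(F2)] Suppose that $M$ is loopless and realised over $\mathbb C$, and let $W\subseteq X_E$ be the closure of the arrangement complement. Then $W$ is smooth and transversal to the torus orbits. Its class is $\ctop(\cQ_M)$, and its logarithmic tangent bundle has $K$-class $\cS_M|_W-1$.
\item[(F3)] For fixed $E$ and $r$, each polynomial in the Chern classes of $\cS_M$ and $\cQ_M$ is \emph{valuative}. That is, it respects all linear relations among the indicator functions of matroid polytopes.
\end{enumerate}
We also use the following results of Derksen and Fink \cite{DF}.
\begin{enumerate}
\item[(F4)] The indicator function of every matroid polytope is an integer combination of those of Schubert matroids of the same rank on $E$, which are realisable over $\mathbb C$. The Tutte polynomial is valuative.
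\end{enumerate}

The next theorem will give the contribution of a single cell. It is important that the fan in it is arbitrary, and need not be related to the flats of the matroid.

\begin{theorem}\label{thm:local}
Let $M$ be a loopless matroid of rank $d+1$, and let $L$ be a rational subspace with $B(M)+L=B(M)$. Let $\Sigma$ be a unimodular fan with support $B(M)/L$, and regard its Courant functions $x_\rho$ as functions on $B(M)$. Then
$$\Big(\prod_\rho\td(x_\rho)\cdot H_y(\clog)\Big)(L)=P_M(y).$$
Furthermore, for every $f$ as above and every integer combination $\varphi$ of the $x_\rho$,
$$\Big(e^\varphi\prod_\rho\td(x_\rho)\cdot R_f(\clog)\Big)(L)\in\Z.$$
\end{theorem}

\begin{proof}
Let $k=\dim L$. After splitting the lattice, we may replace $\Sigma$ by its product with the fan of $(\mathbb P^1)^k$. The cycles in the statement are invariant along $L$, and $(\mathbb P^1)^k$ has Todd genus one. So the old weight on $L$ is the new weight at the origin, and we may assume $L=0$.

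Extend $\Sigma$ to a complete unimodular fan, with toric variety $Y_0$. The new Courant functions vanish on $B(M)$, so that $\prod_\rho\td(x_\rho)$ acts on cycles in $B(M)$ as the Todd class of $Y_0$. Consider the cycle $R_f(\clog)$. Near an interior point of a cone of $\Sigma$, it is invariant under translations along that cone, since $\clog$ and the intersection product are. It is therefore supported on cones of $\Sigma$, and defines a Chow class on $Y_0$. Let $A$ be the divisor on $Y_0$ given by $\varphi$.

Choose a smooth projective toric variety $Y$ dominating both $Y_0$ and $X_E$. The Todd class of $Y$ pushes forward to that of $Y_0$, so by the projection formula we may compute on $Y$. The Chow ring of $X_E$ is generated by divisors. Hence (F1) and the rule $(\varphi\cdot Z)\cdot Z'=\varphi\cdot(Z\cdot Z')$ show that $R_f(\clog)=R_f(c(\cS_M))\ctop(\cQ_M)$. Omitting pullbacks, the number which we have to find is
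$$\nu(M):=\deg_Y\big(e^A\,R_f(c(\cS_M))\,\ctop(\cQ_M)\,\td(Y)\big).$$

We now fix $Y$, $A$ and $f$, and let $M$ vary over all matroids of rank $d+1$ on $E$. By (F3) the function $\nu$ is valuative, and by (F1) it vanishes if $M$ has a loop. Let $M$ be loopless and realised over $\mathbb C$, and let $W'\subseteq Y$ be the preimage of $W$. Since $W$ is transversal to the orbits, the statements in (F2) hold for $W'$ as well. The residue sequence gives $\td(W')=\big(\td(\cS_M)\td(Y)\big)|_{W'}$. The classical Riemann--Roch theorem then yields
$$\nu(M)=\chi\big(W',\cO(A)\otimes f(T_{W'}(-\log))\big)\in\Z.$$
By (F4), $\nu(M)$ is an integer for every $M$. This is the second claim.

For the first claim take $A=0$ and $f=\wedge^iT^\vee$. In the realisable case, $\Omega^i_{W'}(\log)$ has no higher cohomology, and its space of sections is the $i$-th cohomology group of the arrangement complement \cite{ESV}. Thus $\nu(M)$ is the coefficient of $y^i$ in $P_M$. Both numbers are valuative and vanish in the presence of a loop, so by (F4) they agree for every $M$.
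\end{proof}

\section{The Compact Core}

To add up the contributions of Theorem~\ref{thm:local} we need a unimodular triangulation. There are two obstacles: the boundary, and the irrational translations which may occur in the atlas. We remove them in turn.

\subsection{Collars}

Near a boundary point, a transition map changes the finite coordinates by an affine map, and adds to each infinite coordinate an affine function of the finite ones. Indeed, a bounded coordinate cannot depend on an infinite one, each infinite coordinate belongs to one local branch of the boundary, and the map is invertible over $\Z$. So each branch has a well-defined primitive vector pointing towards it.

We allow a boundary divisor to cross itself, and therefore separate the branches. Let $\partial$ be the compact space of pairs consisting of a boundary point and a local branch through it. Gluing chart neighbourhoods of these pairs gives a tropical manifold $O\supseteq\partial$ with a local isomorphism $O\to X$. In the absence of self-crossings, $O$ is just a disjoint union of neighbourhoods of the boundary divisors. In a chart of $O$, let $x$ be the coordinate which is infinite on $\partial$, and let $e=\partial/\partial x$.

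\begin{lemma}\label{lem:collar}
Near $\partial$ there is a piecewise affine function $\gamma$ with integer slopes such that $N:=\{\gamma\ge0\}$ is a compact neighbourhood of $\partial$, and such that the following holds. For $p\in X$ let $J(p)$ be the set of preimages of $p$ in $N$, and let $\gamma_j,e_j$, for $j\in J(p)$, be the germs at $p$ induced by $\gamma,e$. Then translation along $e_j$ increases $\gamma_j$ at unit speed, and does not change $\gamma_i$ for $i\ne j$.
\end{lemma}

\begin{proof}
Choose finitely many charts of $O$, with coordinates $x^\alpha$ as above, and on each a piecewise affine function $\delta_\alpha$ with integer slopes and values in $[0,1]$. We require that $\delta_\alpha=1$ outside a compact subset of the chart, that near each boundary point $\delta_\alpha$ is independent of the infinite coordinates, and that the interiors of the sets $\{\delta_\alpha=0\}$ cover $\partial$. Such functions are obtained by taking maxima and minima of affine functions of single coordinates. On the union of these interiors, put
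$$\gamma:=\max\{x^\alpha-C_1\delta_\alpha\ :\ \delta_\alpha<1\}-C_2.$$
The differences $x^\alpha-x^\beta$ are bounded where $\delta_\alpha,\delta_\beta<1$. So if the integer $C_1$ is large, each term ceases to be maximal before $\delta_\alpha$ reaches one, and $\gamma$ is continuous and piecewise affine.

Near each point of $\partial$, the function $\gamma-x$ is independent of all infinite coordinates. This gives the required property near each boundary point, for the branches through that point. As $C_2$ grows, $N$ shrinks to $\partial$, and the lemma follows by compactness.
\end{proof}

We put $g_j:=\max(\gamma_j,0)$, and call the set $K$ on which all $g_j$ vanish the \emph{core}. It is a compact polyhedral subset of $X^\circ$. Following the commuting vectors $e_j$ backwards, we see that each point of $X$ can be written uniquely as
\begin{equation}\label{eq:collar}
p+\sum_{j\in J(p)}s_je_j,\qquad p\in K,\quad s_j\in[0,\infty].
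\end{equation}
In particular, both $X$ and $X^\circ$ deformation retract onto $K$.

Both sides of Theorem~\ref{thm:main} can be computed near $K$. The Euler characteristic of a constructible sheaf on a compact space is the alternating sum of its ranks over the open cells of a suitable decomposition. We decompose $K$ into cells on which the local data are constant, and use \eqref{eq:collar}. The three cases $s_j=0$, $0<s_j<\infty$ and $s_j=\infty$ give the factors $1$, $-1$ and $1/(1+y)$. Hence
\begin{equation}\label{eq:chi}
\chi_y(X)=\sum_{I}(-1)^{\dim I}\frac{P_I(y)}{(1+y)^{|J(I)|}},
\end{equation}
where $I$ runs over the cells of $K$, and $P_I$ and $J(I)$ refer to an interior point of $I$.

For the Chern class we use the representative
\begin{equation}\label{eq:chern}
c=\prod_j(1+g_j)\cdot\clog,
\end{equation}
where the product near $p$ is over $J(p)$. To see that it represents $c(X)$, replace $g_j$ by $\max(\gamma_j-s,0)$ and let $s$ run from $0$ to $\infty$. Near a boundary stratum, $\clog$ is the Cartesian product of the CSM cycle of the stratum with the infinite directions. So the term $\prod_{j\in J}g_j\cdot\clog$ moves to the CSM cycle of the stratum in which the branches $J$ meet, and we obtain a rational equivalence between $c$ and $c(X)$.

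Wherever $g_j>0$, the cycle $c$ is invariant along $e_j$. Its products can therefore be computed in $X^\circ$, and their zero-dimensional parts lie in $K$. Thus each Chern number of $X$ is a sum of local multiplicities at points of $K$.

\subsection{A Unimodular Triangulation}

We define the \emph{type} of a point $p\in K$ to be the isomorphism class of the germ of $X^\circ$ at $p$, together with the unordered family $(\gamma_j,e_j)_{j\in J(p)}$. Only finitely many types $\tau$ occur. Let $K_\tau$ be the set of points of type $\tau$, and let $\chi_c(K_\tau)$ be its Euler characteristic with compact supports.

By \eqref{eq:chi}, $\chi_y(X)$ has the form $\sum_\tau a(\tau)\chi_c(K_\tau)$, where $a(\tau)$ depends only on the type. The same holds for each Chern number: the local multiplicity depends only on the type, and $K_\tau$ is finite whenever this multiplicity is not zero. We may therefore change the core and its neighbourhood, as long as we keep the types and the numbers $\chi_c(K_\tau)$.

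\begin{lemma}\label{lem:rational}
Without changing the types or the numbers $\chi_c(K_\tau)$, we may assume that $K$, the transition maps near $K$, and the functions $\gamma_j$ are defined over $\Q$.
\end{lemma}

\begin{proof}
Cover $K$ by the interiors of finitely many small compact polyhedral subsets of charts. Their overlaps are semilinear, that is, Boolean combinations of half-spaces. On each overlap, the transition map has finitely many affine pieces. In each chart, $K$ is a semilinear set of the form $\{\gamma_j\le0\text{ for all }j\}$, for finitely many functions $\gamma_j$. All of this is described by linear forms with integer coefficients, together with a finite vector $t$ of real constants.

Keep the integer coefficients and the vectors $e_j$, and let $t$ vary subject to the following conditions.
\begin{enumerate}
\item The charts and overlaps are open in their Bergman fans, and the transition maps are locally affine gluing data for a Hausdorff space. They respect $K$, and the germs $(\gamma_j,e_j)_{j\in J(p)}$ at each $p\in K$.
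\item The set $K$ is compact. We express this by requiring it to be a union of closed bounded semilinear subsets of the charts, whose constants we include in $t$.
\item In each chart, the germ of the data at any point of $K$ is a translate of one of the finitely many germs which occurred there originally.
\item The numbers $\chi_c(K_\tau)$ have their original values.
\end{enumerate}
These are first-order conditions without parameters in the ordered group $(\R,+,<)$. For the last one, we use that the Euler characteristic is definable in families \cite[Chapter~4]{vdD}. By quantifier elimination \cite[Chapter~1]{vdD}, the admissible $t$ form a Boolean combination of rational half-spaces. This set is not empty, so it contains a rational point.
\end{proof}

Now $K$ is glued from finitely many compact rational polyhedra, along rational subpolyhedra and by rational affine maps. Adding one polyhedron at a time and passing to common subdivisions, we obtain a triangulation with rational vertices. We can arrange that each simplex lies in a chart, and that the type is constant on its interior. By the theorem of Knudsen, Mumford and Waterman \cite[Chapter~III]{KKMS}, a compact polyhedral complex with an integral structure has a unimodular subdivision after scaling by a suitable positive integer. Scaling does not change types. \emph{We may therefore assume that $K$ has a unimodular triangulation.} Let $V$ be its vertex set; we identify simplices with subsets of $V$.

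By \eqref{eq:collar}, a neighbourhood of $K$ is subdivided into the germs of the cells
$$I_J:=I+\sum_{j\in J}\R_{\ge0}\,e_j,\qquad I\text{ a simplex},\quad J\subseteq J(I).$$
These cells are unimodular too. Indeed, the coefficient of $e_j$ is the function $g_j$, which has integer slopes, so the lattice of $I_J$ is the direct sum of the lattice of $I$ and the groups $\Z e_j$.

For $v\in V$ let $x_v$ be the barycentric coordinate of $v$, extended to the cells $I_J$ so as to be constant along the $e_j$. It has integer slopes, and
\begin{equation}\label{eq:one}
\sum_{v\in V}x_v\ \text{ is a constant function.}
\end{equation}
Near an interior point of $I_J$, the surrounding cells form a unimodular fan modulo the span of $I_J$. Its Courant functions are the $g_j$ with $j\in J(I)\setminus J$, together with those $x_v$, $v\notin I$, which do not vanish identically there.

We call a cycle \emph{cellular} if it is a weighted sum of the cells $I_J$. A cycle is cellular if near each interior point of each cell it is invariant under translations along that cell. It follows that all polynomials in the $\clog_i$ are cellular, and that the operators $x_v$ and $g_j$ preserve cellular cycles.

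\section{Counting Cells}

The following lemma distributes the degree of a cycle over the simplices of $K$.

\begin{lemma}\label{lem:count}
Every cellular cycle $Z$ satisfies
$$\deg Z=\sum_I(-1)^{\dim I}\Big(\prod_{v\notin I}\td(x_v)\cdot Z\Big)(I),$$
where $I$ runs over the non-empty simplices of $K$.
\end{lemma}

\begin{proof}
We give weight zero to subsets of $V$ which are not simplices. Let $Z'$ be a cellular cycle, $I$ a simplex and $w\notin I$. By \eqref{eq:corner} and unimodularity,
\begin{equation}\label{eq:step}
(x_w\cdot Z')(I)=Z'(I\cup\{w\}).
\end{equation}
Regard the $x_v$ as formal variables. We define a linear functional $\Phi$ on power series without constant term by the rule
$$\Phi(x_vF):=(F\cdot Z)(v).$$
This is well defined. If a monomial equals $x_vx_wF$ with $v\ne w$, then by \eqref{eq:step} both ways of evaluating it give $(F\cdot Z)(\{v,w\})$. Monomials of degree greater than $d+1$ are sent to zero. Repeated use of \eqref{eq:step} gives
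\begin{equation}\label{eq:phi}
\Phi\Big(F\prod_{v\in I}x_v\Big)=(F\cdot Z)(I)\qquad\text{for }\emptyset\ne I\subseteq V.
\end{equation}

Put $h:=\sum_vx_v$, so that $\Phi(h)=\deg Z$. By \eqref{eq:one}, $h$ acts on cycles as zero. Hence $\Phi(hx_vF)=(hF\cdot Z)(v)=0$ for all $v$ and $F$. The series $(1-e^{-h})\prod_v\td(x_v)$ is the product of $h$ and a series with constant term one, and so its image under $\Phi$ is $\deg Z$. On the other hand, expanding $e^{-h}=\prod_v\big(1-(1-e^{-x_v})\big)$ gives
$$(1-e^{-h})\prod_{v\in V}\td(x_v)=\sum_{\emptyset\ne I\subseteq V}(-1)^{|I|-1}\prod_{v\in I}x_v\prod_{v\notin I}\td(x_v).$$
Applying \eqref{eq:phi} to each term proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $u:=-y/(1+y)$. The class $H_y/(1+y)^d$ is multiplicative, with characteristic series
$$\frac{(1+ye^{-t})\td(t)}{1+y}=\td(t)+ut.$$
By \eqref{eq:chern}, we must therefore find the degree of the cellular cycle
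$$Z:=\prod_j\big(\td(g_j)+ug_j\big)\cdot H_y(\clog).$$
Fix a simplex $I$, and expand the product over $j\in J(I)$. Just as in \eqref{eq:step}, we have $(g_j\cdot Z')(I_J)=Z'(I_{J\cup\{j\}})$ for $j\notin J$. Hence
$$\Big(\prod_{v\notin I}\td(x_v)\cdot Z\Big)(I)=\sum_{J\subseteq J(I)}u^{|J|}\Big(\prod_{v\notin I}\td(x_v)\prod_{j\in J(I)\setminus J}\td(g_j)\cdot H_y(\clog)\Big)(I_J).$$
In each summand, the products run over the Courant functions of the unimodular fan around $I_J$. Since translation along $e_j$ is a local isomorphism, the Bergman fan at an interior point of $I_J$ is the same as at an interior point of $I$. So by Theorem~\ref{thm:local}, each weight on the right is $P_I(y)$, and the sum is
$$(1+u)^{|J(I)|}P_I(y)=\frac{P_I(y)}{(1+y)^{|J(I)|}}.$$
Lemma~\ref{lem:count} and \eqref{eq:chi} now give $\deg Z=\chi_y(X)$.
\end{proof}

For $y=0$ every simplex contributes exactly one, and the Todd genus is the alternating count of the simplices.

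\begin{proof}[Proof of Theorem~\ref{thm:cobordism}]
The case $d=0$ is trivial, so let $d>0$. By the Hattori--Stong theorem, a system of rational Chern numbers comes from a closed stably almost complex manifold if all the numbers $\deg R_f(c)$ are integers. By Milnor's theorem, it then comes from a smooth projective variety, possibly disconnected. Both results can be found in \cite[Chapter~VII]{stong}.

It remains to show that $\deg R_f(c)\in\Z$. Near a simplex $I$, the class \eqref{eq:chern} is formally the Chern class of $T=T^{\log}+\sum_j(L_j-1)$. Here $T^{\log}$ has rank $d$ and Chern class $\clog$, and $L_j$ has rank one and first Chern class $g_j$. The exterior powers of $T$ and $T^\vee$ are integer polynomials in the $L_j^{\pm1}$ and the exterior powers of $T^{\log}$ and its dual. So near $I$, the cycle $R_f(c)$ is an integer combination of cycles
$$e^{\sum_ja_jg_j}\prod_{j\in J(I)}\td(g_j)\cdot R_{f'}(\clog),\qquad a_j\in\Z.$$
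Apply Lemma~\ref{lem:count} to $Z=R_f(c)$. By the second part of Theorem~\ref{thm:local}, the term of each simplex is an integer.
\end{proof}

\section{The Genus of a Transversal Intersection}

Let $M$ and $N$ be loopless matroids on $E$. Let $w\in\R^E/\R\mathbf 1$ be generic, meaning that it lies in no proper rational subspace, and put
$$Z_w:=B(M)\cap(w-B(N)).$$
If $M=N$ is the cycle matroid of a linkage with one degree of freedom, this is the tropical configuration curve of \cite{STW}, whose genus is found there by traversing it. Let $\iota$ be the involution of $X_E$ induced by $p\mapsto-p$.

\begin{proposition}\label{prop:fiber}
The set $Z_w$ is empty or a tropical manifold, and
$$\chi(Z_w)=\deg\Big(\td(\cS_M)\ctop(\cQ_M)\cdot\iota^*\big(\td(\cS_N)\ctop(\cQ_N)\big)\cdot\td(X_E)\Big).$$
\end{proposition}

\begin{proof}
The first step is the transversality argument of \cite[Lemma~2]{STW}. Let $p\in Z_w$, and let $L_1$ and $L_2$ be the spaces of vectors which are constant on the level sets of $p$ and of $w-p$, respectively. The rational subspace $L_1+L_2$ contains $w$, so it is the whole space. The lattices of $L_1$ and $L_2$ are generated by the indicator vectors of two partitions of $E$. Together these form the incidence matrix of a bipartite graph, which is totally unimodular. So the two lattices generate the whole lattice.

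By \cite{AK}, near $p$ the two fans have the form $\Sigma_i\times L_i$, where $\Sigma_i$ is isomorphic to a product of Bergman fans. Therefore $Z_w$ is locally isomorphic to $\Sigma_1\times\Sigma_2\times(L_1\cap L_2)$. A product of Bergman fans is the Bergman fan of a parallel connection, so $Z_w$ is a tropical manifold. The polynomials $P_p$ are multiplicative under products. Hence the cycle $\clog$ of $Z_w$ is the transversal intersection of the cycles $\clog$ of $B(M)$ and of $w-B(N)$.

The cells of $Z_w$ have the form $\sigma\cap(w-\tau)$ for braid cones $\sigma,\tau$, and their recession cones $\sigma\cap(-\tau)$ are braid cones again. Near a boundary point of the tropical permutohedral variety, $Z_w$ is thus invariant along the infinite directions, and its closure $X$ is a compact tropical manifold. The boundary divisors of $X$ are cut out by the toric ones, so that $c(X)$ is represented by $\prod_\rho(1+x_\rho)\cdot\clog$, where $\rho$ runs over the rays of the braid fan. The degree of a stable intersection does not change under translation. By (F1), the Todd genus of $X$ is therefore the right hand side of the formula. By Theorem~\ref{thm:main} it is also $\chi(X)=\chi(Z_w)$. If $Z_w$ is empty, both sides vanish.
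\end{proof}

\section{Examples}

\subsection{Polygons}

For a closed polygon with $n\ge3$ bars, $M=N$ is the uniform matroid of rank $n-1$ on $n$ elements. Then $\cQ_M$ is the line bundle of a unit simplex $\Delta$, and $\td(\cS_M)=\td(\cQ_M)^{-1}$. With $\alpha=c_1(\cQ_M)$ and $\beta=\iota^*\alpha$, Proposition~\ref{prop:fiber} becomes
$$\chi(Z_w)=\deg\big((1-e^{-\alpha})(1-e^{-\beta})\td(X_E)\big).$$
The simplices $\pm\Delta$ have no interior lattice points, and $\Delta+(-\Delta)$ has exactly one. Ehrhart reciprocity gives $\chi(Z_w)=1+(-1)^{n-1}$. For $n=3$ we find the two realisations of a triangle, and for $n=4$ the classical genus one of the four-bar linkage.

\subsection{Surfaces and Threefolds}

For $d=2$, Theorem~\ref{thm:main} gives Noether's formula for every compact tropical surface, together with a companion for one-forms:
$$\chi(X)=\frac{c_1^2+c_2}{12},\qquad \chi(X,\mathcal F^1)=\frac{c_1^2-5c_2}{6}.$$
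No Delzant face structure is needed. For $d=3$ we get $c_1c_2=24\chi(X)$.

\subsection{Integral Affine Manifolds}

A closed manifold with an affine atlas whose linear parts lie in $GL_d(\Z)$ is a tropical manifold with $c(X)=1$. Theorem~\ref{thm:main} says that its Euler characteristic vanishes for $d>0$. This is a known case of Chern's conjecture, contained in Klingler's theorem \cite{klingler}.

\medskip
We end by pointing out what Theorem~\ref{thm:cobordism} leaves open. The variety in it may be disconnected, so the theorem gives congruences but no inequalities. It would be interesting to know which Chern numbers occur for connected tropical manifolds.

\end{document}
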